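# Affine PI Hopf algebras are Noetherian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finitely generated Hopf algebra satisfying a polynomial identity is Noetherian, over any field. This answers a question of Brown from 2007. We deduce that every PI Hopf algebra is a directed union of Noetherian Hopf subalgebras, is flat over all its coideal subalgebras, and is faithfully flat over all its Hopf subalgebras. This proves a conjecture of Skryabin, without its hypothesis of finite generation.

## 1. Introduction

Throughout, $k$ is an arbitrary field. An algebra is *affine* if it is finitely generated, *PI* if it satisfies a polynomial identity, and *locally PI* if its affine subalgebras are PI. It is *residually finite-dimensional* if its ideals of finite codimension intersect in zero.

Affine PI algebras are often not Noetherian. Brown asked whether a Hopf structure restores the Hilbert basis theorem.

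> **Question** ([Br, Question C(iii)]). Is every affine PI Hopf algebra Noetherian?

The question is repeated by Goodearl [Go] and by Brown and Gilmartin [BG, Question E].

### Previous results

- The answer is yes for commutative Hopf algebras. It is also yes for commutative-by-finite Hopf algebras over an algebraically closed field (Brown and Couto [BC, Theorem 2.3]).
- The structure theory of Wu and Zhang [WZ] for PI Hopf algebras assumes both the affine and the Noetherian condition.
- Skryabin [Sk2] recorded two weaker statements as open: that affine PI Hopf algebras are representable, and that they are residually finite-dimensional. He conjectured that they are flat over all right coideal subalgebras and faithfully flat over all Hopf subalgebras [Sk2, Conjecture 0.3]. He proved this assuming residual finite-dimensionality and the ascending chain condition on annihilators.
- The converse implication, Noetherian implies affine, was proved for pointed Hopf algebras by Jia and Zhang [JZ]. Huang, Tang, Wang and Zhang [HTWZ] recently proved it for Hopf algebras with no free subalgebra of rank two, which includes the locally PI case. They leave Brown's question open. They announce a sequel on when affine Hopf algebras are Noetherian, which I have not seen.

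### New results

**Theorem A.** *Every affine PI Hopf algebra $H$ is left and right Noetherian. More generally, $H\otimes R$ is right (left) Noetherian for every right (left) Noetherian $k$-algebra $R$.*

**Corollary.** *Every affine PI Hopf algebra is representable, residually finite-dimensional, AS-Gorenstein, Auslander–Gorenstein and GK-Cohen–Macaulay. Every affine Hopf algebra of Gelfand–Kirillov dimension one is Noetherian.*

**Theorem B.** *Let $H$ be any locally PI Hopf algebra.*

1. *$H$ is a directed union of affine Noetherian Hopf subalgebras.*
2. *$H$ is left and right flat over every one-sided coideal subalgebra, and left and right faithfully flat over every Hopf subalgebra.*
3. *$H$ is left and right coherent, its antipode is bijective, and $\operatorname{GKdim}H$ is an integer or $\infty$.*
4. *The following are equivalent:*
   - *(i) $H$ is affine;*
   - *(ii) $H$ is finitely generated as a Hopf algebra;*
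   - *(iii) the augmentation ideal is finitely generated as a left or as a right ideal;*
   - *(iv) $H$ is left or right Noetherian.*

Part 2 contains Skryabin's conjecture. In part 4, the implication (iv)$\Rightarrow$(i) is due to [HTWZ].

One step of the proof uses neither a polynomial identity nor finite generation. It gives the following criterion.

**Theorem C.** *Let $H$ be a semiprime right Goldie Hopf algebra with classical quotient ring $D$. If $D\otimes D^{\mathrm{op}}$ is right Noetherian, then $H$ is Noetherian.*

For example, a Hopf algebra is Noetherian if it is an Ore domain with the same quotient division algebra as a Weyl algebra or a quantum torus. The general question whether affine Hopf algebras of finite GK dimension are Noetherian [BZ, Question 3.1] is not settled here.

### Method

One step of the proof resembles the cancellation technique of Jia and Zhang [JZ, §5]. They select an extremal term in a relation, comultiply the relation, and apply a linear functional to one tensor factor to remove an unwanted left factor.

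Their extremal terms come from an order on words, adapted to pointed coalgebras. Ours come from nilpotence: we take an element $t$ in the last nonzero product of a sequence of ideals. Comultiplying the resulting relation $t\mathfrak p=0$ and cancelling $t$ shows that $H$ is not much larger than $H/\mathfrak p$ (Section 3).

For affine PI Hopf algebras this yields the ascending chain condition at one minimal prime. Tensoring with the generic representations of $H$ then gives the full ascending chain condition (Section 5). Borrowed ideas are credited where they occur.

## 2. Conventions and quoted results

We write $\Delta(h)=h_1\otimes h_2$, with summation understood, and $H^+=\ker\varepsilon$. The antipode $S$ is not assumed bijective. Since $H^{\mathrm{op,cop}}$ is again a Hopf algebra, each one-sided statement has a mirror image. Tensor products of $H$-modules carry the diagonal action.

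Let an algebra be generated by a finite-dimensional subspace $C\ni1$. It has *subexponential growth* if $(\dim C^n)^{1/n}\to1$.

Every finite subset of $H$ lies in a finite-dimensional subcoalgebra $C$. Choose a basis $c_j$ of $C$ and write $\Delta(c_j)=\sum_i c_i\otimes u_{ij}$. The entries of $u=(u_{ij})$ span $C$, and
$$\Delta(u_{ij})=\sum_p u_{ip}\otimes u_{pj},\qquad uS(u)=S(u)u=1,$$
where $S$ is applied entrywise. We call $u$ a *matrix of $C$*.

We use the following standard facts about an affine PI algebra $A$ with prime radical $N$. See [Pr] and [MR, Chapter 13].

**(R1)** Primitive ideals of $A$ have finite codimension (Amitsur–Procesi). The Jacobson radical of $A$, and hence $N$, is nilpotent (Razmyslov–Kemer–Braun [Bra]).

**(R2)** $A$ has finitely many minimal primes $P$. The ring $A/N$ is Goldie, with quotient ring $\prod_P Q(A/P)$. Each $Q(A/P)$ is simple and finite-dimensional over its centre, which is a finitely generated field extension of $k$ (Posner, Procesi).

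**(R3)** $A$ has finite GK dimension [Be], hence subexponential growth.

The proof of Theorem A uses one further result.

**(R4)** [Sk1, Theorem A(i)] The antipode of a weakly finite Hopf algebra is injective.

Here *weakly finite* means that $xy=1$ implies $yx=1$ for square matrices. Residually finite-dimensional algebras and Noetherian algebras are weakly finite.

The remaining results are needed only for the Corollary and Theorems B and C.

**(R5)** An affine right Noetherian PI algebra is *representable*, meaning that it embeds in a finite-dimensional algebra over an extension field [An]. By Malcev's theorem it is then residually finite-dimensional.

**(R6)** [WZ, Theorems 0.1, 0.2] An affine Noetherian PI Hopf algebra is AS-Gorenstein, Auslander–Gorenstein and GK-Cohen–Macaulay. Its GK dimension equals its injective dimension.

**(R7)** [Sk2, Corollary 0.2] A residually finite-dimensional Noetherian PI Hopf algebra is left and right flat over every right coideal subalgebra. It is a projective generator on both sides over every Hopf subalgebra.

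**(R8)** [Sc, Theorem 6.1] A Hopf algebra of finite left or right uniform dimension has bijective antipode.

## 3. Cancelling an extremal element

In any Hopf algebra $H$, the antipode axiom gives
$$t_1h\otimes t_2=\Delta(th_1)\,\bigl(1\otimes S(h_2)\bigr)\qquad(t,h\in H).\tag{1}$$
For $t\in H$ put
$$V_t=\{(\mathrm{id}\otimes f)\Delta(t): f\in H^*\}.$$
This space is finite-dimensional, and $\Delta(V_t)\subseteq V_t\otimes H$.

**Lemma 3.1.** *Let $t\ne0$. Then $V_t$ contains an element $v$ with $\varepsilon(v)=1$, and $V_tH=H$. If $V_th=0$, then $S(h)=0$.*

*Proof.* Choose $f$ with $f(t)=1$ and put $v=(\mathrm{id}\otimes f)\Delta(t)$. Then $\varepsilon(v)=1$, so $1=v_1S(v_2)\in V_tH$. If $V_th=0$, then
$$S(h)=S(h)S(v_1)v_2=S(v_1h)v_2=0.\qquad\square$$

The next argument extends Sweedler's proof that a Hopf algebra containing a nonzero integral is finite-dimensional [Sw].

**Proposition 3.2.** *Let $J$ be a nilpotent Hopf ideal of any Hopf algebra $H$. Then each $J^i/J^{i+1}$ is a finitely generated right $H/J$-module.*

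*Proof.* Let $s$ be largest with $J^s\neq0$, where $J^0=H$. We have
$$\Delta(J^n)\subseteq\sum_{i+j=n}J^i\otimes J^j,\qquad S(J^n)\subseteq J^n.$$
Hence $G=\bigoplus_{i=0}^sG_i$, with $G_i=J^i/J^{i+1}$, is a graded Hopf algebra. We work in $G$.

Choose $0\ne t\in G_s$. Since $t$ has top degree, $tG=tG_0$. Therefore
$$\Delta(tG)=\Delta(t)\Delta(G_0)\subseteq V_tG_0\otimes G.$$
By (1), $t_1h\otimes t_2\in V_tG_0\otimes G$ for all $h\in G$. Applying functionals to the second factor gives $V_tG\subseteq V_tG_0$.

By Lemma 3.1, $G=V_tG_0$. So $G$ is a finitely generated right $G_0$-module, and so is each direct summand $G_i$. $\square$

**Proposition 3.3.** *Let $H$ be a residually finite-dimensional Hopf algebra. Let $\mathfrak p$ be an ideal with $t\mathfrak p=0$ for some $t\neq0$. Then there is an integer $m\geq 1$ such that*
$$\dim W\le m\,\dim\bigl((W+\mathfrak p)/\mathfrak p\bigr)$$
*for every finite-dimensional subcoalgebra $W$ of $H$.*

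*Proof.* Write $\Delta(t)=\sum_i x_i\otimes z_i$ with the $z_i$ linearly independent, so that the $x_i$ span $V_t$. Choose a finite-dimensional quotient algebra $\pi:H\to F$ in which the $\pi(z_i)$ remain independent. Define linear maps
$$\theta:H\to (H/\mathfrak p)\otimes F,\qquad \theta(h)=\overline{h_1}\otimes\pi S(h_2),$$
$$\psi:(H/\mathfrak p)\otimes F\to H\otimes F,\qquad \psi(\bar h\otimes y)=\bigl((\mathrm{id}\otimes\pi)\Delta(th)\bigr)(1\otimes y).$$
The map $\psi$ is well defined because $t\mathfrak p=0$. By (1),
$$\psi\theta(h)=\sum_i x_ih\otimes\pi(z_i).$$

Thus $\theta(h)=0$ implies $V_th=0$. Then $S(h)=0$ by Lemma 3.1, and $h=0$ by (R4). So $\theta$ is injective. It maps $W$ into $((W+\mathfrak p)/\mathfrak p)\otimes F$, so we may take $m=\dim F$. $\square$

## 4. Two consequences of subexponential growth

We begin with a matrix form of the classical counting proof of the Ore condition.

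**Lemma 4.1.** *Let $B$ be an affine algebra of subexponential growth, and let $a\in M_r(B)$. If $x\mapsto ax$ is injective on columns, then $ay=b\cdot1$ for some $y\in M_r(B)$ and $0\ne b\in B$. If $x\mapsto xa$ is injective on rows, the same holds with $ya=b\cdot1$.*

*Proof.* By symmetry we treat columns. Choose a finite-dimensional generating space $C$ containing $1$ and the entries of $a$. Put $W_n=C^n$ and $d_n=\dim W_n$. By subexponential growth, some $n$ satisfies $d_{n+1}<(1+r^{-2})d_n$.

The subspace $aW_n^{\oplus r}$ has codimension $r(d_{n+1}-d_n)$ in $W_{n+1}^{\oplus r}$. Let $e_1,\dots,e_r$ be the standard columns. Requiring $e_ib\in aW_n^{\oplus r}$ for all $i$ imposes at most $r^2(d_{n+1}-d_n)<d_{n+1}$ linear conditions on $b\in W_{n+1}$. So there is a nonzero solution $b$. The preimages of the $e_ib$ are the columns of $y$. $\square$

The next proof uses the coideal of denominators from [HTWZ, Lemma 3.1], in a form that does not need a bijective antipode.

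**Proposition 4.2.** *Let $C\ni1$ be a finite-dimensional subcoalgebra of a Hopf algebra $H$. Suppose the algebra $B$ generated by $C$ has subexponential growth. Then the algebra $K$ generated by $C+S(C)$ is a Hopf subalgebra.*

*Proof.* The space $E=S(C)$ is a subcoalgebra, and $B$ and $K$ are subbialgebras. It suffices to prove $S(E)\subseteq K$.

Let $u$ be a matrix of $C$. It is invertible over $H$, so Lemma 4.1 gives $yu=b\cdot1$ with $y\in M_r(B)$ and $0\ne b\in B$. Then $bS(u)=y$, so $bE\subseteq B$. For $e\in E$, identity (1) gives
$$b_1e\otimes b_2=\Delta(be_1)(1\otimes S(e_2))\in B\otimes H.$$
Hence $V_bE\subseteq B$.

Choose $v\in V_b$ with $\varepsilon(v)=1$. Since $V_b\subseteq B$, we have $\Delta(v)\in V_b\otimes B$. Therefore
$$S(e)=S(e)S(v_1)v_2=S(v_1e)v_2\in S(B)B\subseteq K.\qquad\square$$

The following is a growth analogue of Sciandra's theorem (R8). We need it before any chain condition is available.

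**Proposition 4.3.** *A weakly finite affine Hopf algebra $H$ of subexponential growth has bijective antipode.*

*Proof.* By (R4), $S$ is injective. Let $u\in M_r(H)$ be a matrix of a finite-dimensional subcoalgebra generating $H$. Since $S(H)$ is a subalgebra, it suffices to show that the entries of $u$ lie in $S(H)$.

Let $a=u^{\mathsf T}$, so that $\Delta(a_{ij})=\sum_p a_{pj}\otimes a_{ip}$. Suppose a column $x$ over $H$ satisfies $ax=0$. Applying $S$ gives $S(x)^{\mathsf T}S(u)=0$, so $S(x)=0$ and $x=0$. Thus $a$ acts injectively on columns with entries in any free left $H$-module. Also, Lemma 4.1 gives $ay=b\cdot1$ with $b\neq0$.

Let $M$ be the left module with generators $x_1,\dots,x_r$ and relations $\sum_p a_{ip}x_p=0$. The left module $H\otimes M$ is free. Indeed, $h\otimes x\mapsto h_1\otimes h_2x$ is an isomorphism onto it from the free module on the vector space $M$, with inverse $h\otimes x\mapsto h_1\otimes S(h_2)x$.

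Put $z_j=\sum_l y_{jl}\otimes x_l\in H\otimes M$. Then
$$\sum_j(a_{pj}\otimes1)z_j=b\otimes x_p,\tag{2}$$
and consequently
$$\sum_j\Delta(a_{ij})z_j=b\otimes\sum_p a_{ip}x_p=0.$$
Since $H\otimes M$ is free, all $z_j$ vanish. By (2), all $x_p$ vanish.

So $M=0$, which means that $a'a=1$ for some $a'\in M_r(H)$. Applying $S$ gives $S(u)S(a')^{\mathsf T}=1$. Hence $u=S(a')^{\mathsf T}$. $\square$

## 5. Descent from the quotient ring

The finiteness hypothesis in the next theorem says that $H$ has finite reduced rank at one minimal prime. Such ranks were used for PI Hopf algebras in [Sk2].

**Theorem 5.1.** *Let $H$ be a Hopf algebra with bijective antipode and nilpotent prime radical $N$. Suppose $H/N$ is right Goldie, with semisimple quotient ring $D$. Suppose $D$ has a simple factor $Q$ such that*
$$(N^j/N^{j+1})\otimes_HQ\ \text{ is a finitely generated right $Q$-module for all }j\ge0.\tag{3}$$
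*If $R$ is an algebra for which $Q\otimes D^{\mathrm{op}}\otimes R$ is right Noetherian, then $H\otimes R$ is right Noetherian.*

*Proof.* All modules in this proof are right modules. For an $H$-module $M$, the diagonal modules $M\otimes H$ and $H\otimes M$ are both free on the vector space $M$. The isomorphisms from the free modules are
$$x\otimes h\mapsto xh_1\otimes h_2,\quad\text{with inverse}\quad x\otimes h\mapsto xS(h_1)\otimes h_2,\tag{4}$$
$$h\otimes x\mapsto h_1\otimes xh_2,\quad\text{with inverse}\quad h\otimes x\mapsto h_1\otimes xS^{-1}(h_2).\tag{5}$$

Let $E$ be the injective hull of the $H$-module $Q$. Call an $H$-module $X$ *negligible* if $\operatorname{Hom}_H(X,E)=0$. Negligible modules are closed under submodules, quotients, extensions and direct sums. A nonzero free module is not negligible.

The functor $-\otimes_HQ$ is exact on $H/N$-modules, since it is a direct summand of Ore localization.

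**Step 1.** *If $XN=0$ and $X\otimes_HQ=0$, then $X$ is negligible.*

Suppose $f:X\to E$ is nonzero. Since $Q$ is essential in $E$, the submodule $X'=f^{-1}(Q)$ has a nonzero map to $Q$. Hence $X'\otimes_HQ\ne0$. By exactness this module embeds in $X\otimes_HQ=0$, a contradiction.

**Step 2.** *If $M\ne0$, then the diagonal module $D\otimes M$ is not negligible.*

Suppose it is. Then so is its submodule $(H/N)\otimes M$. Each $N^j/N^{j+1}$ is a quotient of a direct sum of copies of $H/N$, so each $(N^j/N^{j+1})\otimes M$ is negligible. Since $N$ is nilpotent, $H\otimes M$ is negligible. This contradicts (5).

Now put $T=D^{\mathrm{op}}\otimes R$.

**Step 3.** *If $X_1\subseteq X_2\subseteq\cdots$ are right ideals of $H\otimes T$, then the $H$-module $X_{i+1}/X_i$ is negligible for all large $i$.*

Put $Y_j=N^j\otimes T$ and
$$X_{i,j}=(X_i\cap Y_j)/(X_i\cap Y_{j+1})\ \subseteq\ (N^j/N^{j+1})\otimes T.$$
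For fixed $j$, the modules $X_{i,j}\otimes_HQ$ form an ascending chain of $Q\otimes T$-submodules of
$$\bigl((N^j/N^{j+1})\otimes_HQ\bigr)\otimes T.$$
This module is finitely generated by (3), and $Q\otimes T$ is right Noetherian. So the chain stabilizes.

Only finitely many $j$ occur. Hence, for large $i$, we have $(X_{i+1,j}/X_{i,j})\otimes_HQ=0$ for all $j$. By Step 1, each $X_{i+1,j}/X_{i,j}$ is then negligible. These modules are the factors of the finite filtration of $X_{i+1}/X_i$ by the images of the $X_{i+1}\cap Y_j$. This proves Step 3.

**Step 4.** For an $H\otimes R$-module $M$, make $\Phi(M)=D\otimes M$ an $H\otimes T$-module by
$$(d\otimes x)(h\otimes e^{\mathrm{op}}\otimes r)=e\,d\,h_1\otimes x(h_2\otimes r).$$
The functor $\Phi$ is exact. By (4), the map
$$H\otimes T\to\Phi(H\otimes R),\qquad h\otimes e^{\mathrm{op}}\otimes r\mapsto eh_1\otimes h_2\otimes r,$$
is an isomorphism of $H\otimes T$-modules.

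Let $L_1\subseteq L_2\subseteq\cdots$ be right ideals of $H\otimes R$. Under this isomorphism, the $\Phi(L_i)$ form an ascending chain of right ideals of $H\otimes T$. By Step 3, $D\otimes(L_{i+1}/L_i)$ is negligible for large $i$. By Step 2, $L_{i+1}=L_i$ for these $i$. $\square$

**Proof of Theorem C.** The antipode is bijective by (R8). Since $N=0$, condition (3) holds for every simple factor $Q$ of $D$. The ring $Q\otimes D^{\mathrm{op}}$ is a direct factor of $D\otimes D^{\mathrm{op}}$, so it is right Noetherian. Theorem 5.1 with $R=k$ shows that $H$ is right Noetherian. Since $S$ is an anti-automorphism, $H$ is also left Noetherian. $\square$

## 6. Proof of Theorem A

Let $H$ be an affine PI Hopf algebra and $R$ a right Noetherian algebra. We show that $H\otimes R$ is right Noetherian. The left-handed statement follows by passing to $H^{\mathrm{op,cop}}$ and $R^{\mathrm{op}}$.

**Step 1: reduction to the residually finite-dimensional case.** Let $J$ be the intersection of all ideals of finite codimension in $H$. By (R1), $J$ lies in the Jacobson radical and is nilpotent.

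We check that $J$ is a Hopf ideal. Clearly $\varepsilon(J)=0$. If $I$ is an ideal of finite codimension, then so are
$$\{h:S(h)\in I\}\qquad\text{and}\qquad\{h:\Delta(h)\in I\otimes H+H\otimes I\}.$$
Thus $S(J)\subseteq J$, and $\Delta(J)$ vanishes in every $H/I\otimes H/I$. Each finite-dimensional subspace of $H/J$ injects into some $H/I$. Hence $\Delta(J)$ vanishes in $H/J\otimes H/J$, as required.

By Proposition 3.2, the ideals $J^i\otimes R$ form a finite filtration of $H\otimes R$ whose factors are finitely generated right $(H/J)\otimes R$-modules. So it suffices to treat $H/J$.

From now on we assume that $H$ is residually finite-dimensional. By (R3) and Proposition 4.3, its antipode is bijective.

**Step 2: choice of a minimal prime.** Let $N$ be the prime radical and $D$ the quotient ring of $H/N$. By (R1) and (R2), some product $P_1\cdots P_s$ of minimal primes is zero. Take $s$ minimal. Put $\mathfrak p=P_s$ and choose $0\ne t\in P_1\cdots P_{s-1}$, with $t=1$ if $s=1$. Then $t\mathfrak p=0$. Let $Q=Q(H/\mathfrak p)$, which is a simple factor of $D$.

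Let $C\ni1$ be a finite-dimensional subcoalgebra generating $H$, and put
$$d_n=\dim C^n,\qquad \bar d_n=\dim\bigl((C^n+\mathfrak p)/\mathfrak p\bigr).$$
Each $C^n$ is a subcoalgebra. So Proposition 3.3 gives an integer $m$ with
$$d_n\le m\,\bar d_n\qquad\text{for all }n.\tag{6}$$

**Step 3: condition (3) holds.** Suppose that $X=(N^j/N^{j+1})\otimes_HQ$ is not finitely generated over $Q$. Since $Q$ is simple Artinian, $X$ contains a free $Q$-submodule of rank $2m$.

Multiply its basis elements by regular elements of $H/\mathfrak p$ to clear denominators. This gives $x_1,\dots,x_{2m}\in N^j$ whose images in $X$ are $Q$-linearly independent. In particular, for elements $g_i\in H$,
$$\sum_i x_ig_i=0\quad\Longrightarrow\quad g_i\in\mathfrak p\ \text{ for all }i.$$

Choose $l\ge1$ with all $x_i\in C^l$. The linear map
$$(C^n)^{\oplus 2m}\to C^{n+l},\qquad (g_i)\mapsto\sum_i x_ig_i,$$
has kernel inside $(C^n\cap\mathfrak p)^{\oplus2m}$. Together with (6), this gives
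$$d_{n+l}\ \ge\ 2m\,\bar d_n\ \ge\ 2d_n\qquad\text{for all }n.$$
So $H$ has exponential growth, contradicting (R3).

**Step 4: conclusion.** Let $\Lambda$ be a finite-dimensional algebra over a finitely generated field extension $Z$ of $k$, and let $R'$ be a right Noetherian algebra. Then $Z\otimes R'$ is a central localization of a quotient of a polynomial ring over $R'$ in finitely many variables. So it is right Noetherian. The ring $\Lambda\otimes R'$ is a finitely generated module over $Z\otimes R'$, so it is right Noetherian too.

By (R2), this applies to $Q$ and to each simple factor of $D^{\mathrm{op}}$. Applying it twice shows that $Q\otimes D^{\mathrm{op}}\otimes R$ is right Noetherian. All hypotheses of Theorem 5.1 now hold, so $H\otimes R$ is right Noetherian. $\square$

**Proof of the Corollary.** The first assertion follows from Theorem A, (R5) and (R6). The second follows because affine algebras of GK dimension one are PI [SSW]. $\square$

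## 7. Proof of Theorem B

**Part 1.** For a finite-dimensional subcoalgebra $C\ni1$ of $H$, let $H_C$ be the algebra generated by $C+S(C)$. By (R3) and Proposition 4.2, $H_C$ is a Hopf subalgebra. It is affine and PI, so it is Noetherian by Theorem A. The $H_C$ form a directed family with union $H$.

**Part 2.** By (R5), the result (R7) applies to every $H_C$. As noted in [Sk2], flatness then passes to the union. We give the details.

Let $A$ be a right coideal subalgebra of $H$. Then $A_C=A\cap H_C$ is a right coideal subalgebra of $H_C$, so $H_C$ is flat over $A_C$ on both sides. Any finite $A$-linear relation among elements of $H$ is an $A_C$-linear relation in some $H_C$. By the equational criterion for flatness, $H$ is flat over $A$ on both sides. Left coideal subalgebras are handled by passing to $H^{\mathrm{op,cop}}$.

Now let $A$ be a Hopf subalgebra. Then each $H_C$ is faithfully flat over $A_C$. Suppose $I$ is a right ideal of $A$ with $IH=H$. Then $1\in(I\cap A_C)H_C$ for some $C$, and so $1\in I$. Thus $H$ is faithfully flat as a left $A$-module. The other side is symmetric.

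**Part 3.** A finitely generated right ideal of $H$ has the form $IH$, where $I$ is a right ideal of some $H_C$. By part 2, $IH\cong I\otimes_{H_C}H$. This module is finitely presented because $H_C$ is Noetherian. So $H$ is right coherent, and likewise left coherent.

The antipode is bijective on each $H_C$ by Proposition 4.3, hence on $H$. Finally, $\operatorname{GKdim}H=\sup_C\operatorname{GKdim}H_C$ is a supremum of integers by (R6).

**Part 4.** Part 1 gives (i)$\Leftrightarrow$(ii). Theorem A gives (i)$\Rightarrow$(iv), and (iv)$\Rightarrow$(iii) is clear.

Assume (iii), say for right ideals. Then $H^+=K^+H$ for some $K=H_C$. Define
$$\kappa:H\to H\otimes_KH,\qquad\kappa(h)=S(h_1)\otimes h_2.$$
For $a\in K$ we have
$$\kappa(ah)=S(h_1)S(a_1)\otimes a_2h_2=\varepsilon(a)\kappa(h).$$
So $\kappa$ vanishes on $H^+$, and therefore $\kappa(h)=\varepsilon(h)\,1\otimes1$. It follows that
$$1\otimes h=h_1\kappa(h_2)=h\otimes1\qquad\text{in }H\otimes_KH.$$
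Hence $(H/K)\otimes_KH=0$. By faithful flatness, $H=K$, which is affine. $\square$
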